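\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[text={160mm,248mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\pH}{{}^{\mathrm p}\mathcal{H}}
\newcommand{\pD}{{}^{\mathrm p}D}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ce}[1]{\left\lceil #1\right\rceil}

\title{Hodge and Frobenius colevels of varieties of small degree}
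\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
\noindent
We prove theorems of Chevalley--Warning and Ax type that involve only the
dimension and the degree of a variety, and not its equations. A smooth or
local complete intersection affine variety of dimension $n$ and degree
$\delta$, in any codimension, has Hodge or Frobenius colevel at least
$\fl{n/\delta}$. Over $\F_q$, its number of points is therefore divisible by
$q^{\fl{n/\delta}}$. The bound is optimal, and it holds for the intersection
cohomology of every affine variety. For irreducible varieties with arbitrary
singularities it holds up to a constant depending only on $\delta$. We also
prove projective versions and a refinement involving the codimension. The main
step is to show that the Ax--Katz bound passes to all perverse subquotients of
the constant sheaf.

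\medskip\noindent
2020 \textit{Mathematics Subject Classification.} Primary: 14F20; Secondary:
11G25, 14G15, 14N05, 32S35.
\end{abstract}

\tableofcontents

\section{Background and motivation}

Ax \cite{Ax} proved that the number of $\F_q$-points of a hypersurface of
degree $\delta$ in $\A^N$ is divisible by $q^{\ce{N/\delta}-1}$. This paper
studies what remains true for a variety of degree $\delta$ and arbitrary
codimension. The full results are in Section~\ref{sec:results}. In this section
we recall the relevant notions and earlier work, and state the consequences for
point counts.

\subsection{Colevels}

Let $k$ be $\mathbf C$ or an algebraic closure of $\F_p$. We write $\HH^*_c$ for
compactly supported Betti cohomology in the first case, and for $\ell$-adic
cohomology, $\ell\neq p$, in the second.

\begin{definition}
A mixed Hodge structure $V$ has \emph{colevel} $\geq\kappa$ if
$F^\kappa V_{\mathbf C}=V_{\mathbf C}$. A vector space with an action of the
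geometric Frobenius of $\F_q$ has \emph{colevel} $\geq\kappa$ if each eigenvalue
is $q^\kappa$ times an algebraic integer.
\end{definition}

Both conditions are stable under subquotients and extensions, and the twist
$(-1)$ raises the colevel by one. The second condition is insensitive to finite
extensions of $\F_q$.

\subsection{Bounds in terms of equations}

For positive integers $d_1\geq\cdots\geq d_r$, put
\[
\mu_j(N;d_1,\ldots,d_r)=j+\max\left\{0,\ce{\frac{N-j-\sum d_i}{d_1}}\right\}.
\]
The next theorem is the cohomological form of the Ax--Katz theorem
\cite{Ax,Katz}. It is the starting point of our proofs.

\begin{theorem}[{\cite[Theorem 2.1 and \S5.3]{EK}}]\label{thm:EK}
If $X\subset\A^N$ is the zero locus of polynomials of degrees at most
$d_1,\ldots,d_r$, then $\HH^*_c(X)$ has colevel $\geq\mu_0(N;d_1,\ldots,d_r)$.
\end{theorem}

This statement is due to Esnault and Katz. Over $\mathbf C$ it rests on work of
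Deligne--Dimca, Esnault, Esnault--Nori--Srinivas and del~Angel; see \cite{ENS}
and the account in \cite{WZ}. Esnault and Wan \cite{EW} asked whether
$\HH_c^{\dim X+j}(X)$ has colevel $\geq\mu_j$. Wan and Zhang \cite{WZ} proved this,
as did Rai and Shuddhodan independently. Wan and Zhang also reduced the
contribution of the equations in excess of the codimension. In another direction,
Fakhruddin and Rajan \cite{FR} and Fakhruddin \cite{Fa} replaced the ambient
space by other varieties.

\subsection{Bounds in terms of the degree}

All these results depend on a system of equations for $X$. If $X$ has
codimension $c$, the degrees of at least $c$ equations are subtracted from $N$.
For a hypersurface of dimension $n$, on the other hand, Ax's exponent is
\[
\mu_0(n+1;\delta)=\fl{n/\delta},
\]
and the right side makes sense for any variety.

\begin{question}\label{question}
Let $X$ be an irreducible affine variety of dimension $n$ and degree $\delta$. Does
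$\HH^*_c(X)$ have colevel $\geq\fl{n/\delta}$?
\end{question}

We show that the answer is yes for local complete intersections, with no
condition at infinity. For point counts we obtain the following.

\begin{theorem}\label{thm:count}
Let $X\subset\A^N$ and $Y\subset\PP^N$ be closed subvarieties over $\F_q$, of pure
dimension $n$ and degree $\delta$. Assume that they are smooth, or more generally
local complete intersections.
\begin{enumerate}
\item $\#X(\F_q)$ is divisible by $q^{\fl{n/\delta}}$.
\item If $p>\delta$, and $X$ is geometrically irreducible and lies in no
hyperplane, then $\#X(\F_q)$ is divisible by $q^{\ce{N/\delta}-1}$.
\item If $p>\delta$ and $Y$ is geometrically irreducible, then
$\#Y(\F_q)\equiv\#\PP^n(\F_q)$ modulo $q^{\fl{(n+1)/\delta}}$.
\end{enumerate}
\end{theorem}

Item (2) is Ax's theorem with the same exponent, in arbitrary codimension. In
particular, $q$ divides $\#X(\F_q)$ as soon as the degree of $X$ is less than the
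number of variables.

For arbitrary singularities we answer Question~\ref{question} positively for
intersection cohomology. For $\HH^*_c(X)$ itself we obtain the bound only up to
an error depending on $\delta$, so in that generality the question remains open.

The closest earlier result of this kind that we know is Ionescu's
classification \cite{Io}. It shows that a complex projective manifold spanning
$\PP^N$, of degree at most $N$, is rational or Fano. This gives Hodge colevel
$\geq1$ in positive degrees. It concerns smooth projective varieties in
characteristic zero.

The proof projects $X$ onto a hypersurface, as Mumford \cite{BM} and Noma
\cite{No} did in their study of double point divisors. A projection creates
complicated singularities and changes the cohomology. However, the top perverse
cohomology sheaf of $X$ is a quotient of that of its image. We prove that the
bound of Theorem~\ref{thm:EK} is inherited by perverse subquotients
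(Lemma~\ref{lem:hereditary}). The argument combines the induction on hyperplane
sections of Esnault and Katz with the Gysin lemma of Wan and Zhang. The analogous
property for integrality of \emph{stalks} is in Lu and Zheng \cite[\S2]{LZ}.

\section{Colevel bounds in terms of the degree}\label{sec:results}

Write $\Lambda$ for the constant sheaf $\mathbf Q$ or $\mathbf Q_\ell$, and $\pH^b$
for perverse cohomology. We begin with the inheritance property.

\begin{theorem}\label{thm:hereditary}
Let $X\subset\A^N$ be the zero locus of polynomials of degrees at most
$d_1,\ldots,d_r$. Let $P$ be a subquotient of $\pH^b(\Lambda_X)$ for some $b$. Then
$\HH^j_c(X;P)$ has colevel $\geq\mu_j(N;d_1,\ldots,d_r)$ for all $j\geq0$.
\end{theorem}

\begin{corollary}\label{cor:components}
For every irreducible component $Z$ of such an $X$, the group
$\IH_c^{\dim Z+j}(Z)$ has colevel $\geq\mu_j(N;d_1,\ldots,d_r)$.
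\end{corollary}

Thus the Ax--Katz congruence holds separately for each smooth component defined
over $\F_q$. It also holds for a smooth normalization, or a small resolution, of
a component.

The \emph{degree} of a closed subset of $\A^N$ or $\PP^N$ is the sum of the degrees
of its irreducible components. We call a variety $X$ of pure dimension $n$
\emph{cohomologically lci} if $\Lambda_X[n]$ is perverse. Smooth varieties, local
complete intersections, and their quotients by finite groups have this property.

\begin{definition}
Let $X$ be a closed subset of $\A^N$ or $\PP^N$, of degree $\delta$ and codimension
$c\geq1$. An integer $\varepsilon$ is \emph{admissible} for $X$ in either of the
following cases:
\begin{enumerate}
\item[(a)] $\varepsilon=\delta$;
\item[(b)] $\varepsilon=\delta-c+1$, where $X$ is irreducible and lies in no
hyperplane, and the characteristic of $k$ is zero or greater than $\delta$.
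\end{enumerate}
\end{definition}

In case (b) one has $\delta\geq c+1$, so $\varepsilon\geq2$. The number
$\delta-c+1$ is the one in the Eisenbud--Goto conjecture. It does not bound the
degrees of generators of the ideal of $X$ in general \cite{MP}.

\begin{theorem}\label{thm:affine}
Let $X\subset\A^N$ be closed of pure dimension $n$, and let $\varepsilon$ be
admissible for $X$. For $0\leq j\leq n$, the group $\IH^{n+j}_c(X)$ has colevel at
least
\[
j+\fl{\frac{n-j}{\varepsilon}}.
\]
If $X$ is cohomologically lci, the same holds for $\HH^{n+j}_c(X)$.
\end{theorem}

These groups vanish for all other $j$, so the theorem covers every cohomological
degree. For a projective variety $Y\subset\PP^N$, let $\HH^*(Y)_{\mathrm{prim}}$ be
the cokernel of restriction from $\PP^N$.

\begin{theorem}\label{thm:projective}
Let $Y\subset\PP^N$ be cohomologically lci, of dimension $n$ and codimension $c$.
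Let $\varepsilon\geq2$ be admissible for $Y$. Then
\begin{enumerate}
\item $\HH^i(Y)$ has colevel $\geq\fl{(i+1)/\varepsilon}$ for every $i$;
\item $\HH^*(Y)_{\mathrm{prim}}$ has colevel $\geq\fl{(n-c+2)/\varepsilon}$.
\end{enumerate}
\end{theorem}

The last theorem allows arbitrary singularities, in every characteristic.

\begin{theorem}\label{thm:singular}
Let $X\subset\A^N$ be a closed subset of dimension $n$ and degree $\delta\geq2$.
\begin{enumerate}
\item For $0\leq j\leq n$, the group $\HH_c^{n+j}(X)$ has colevel
$\geq j+\ce{\frac12\fl{\frac{n-j}{\delta}}}$.
\item If $\pH^b(\Lambda_X)=0$ for $b<n-e$, then $\HH^*_c(X)$ has colevel
$\geq\fl{n/\delta}-2e$.
\item If $X$ is irreducible, then $\HH^*_c(X)$ has colevel
$\geq\fl{n/\delta}-\delta(\delta-2)$.
\end{enumerate}
\end{theorem}

Item (3) is obtained by finding few equations for $X$ and applying
Theorem~\ref{thm:EK}. It says nothing until $n$ is about $\delta^3$, whereas
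Theorem~\ref{thm:affine} gives colevel one at $n=\delta$.

\subsection*{Conventions}

Over $\mathbf C$, a complex is an object of the bounded derived category of mixed
Hodge modules \cite{Sa}, and a perverse sheaf is a mixed Hodge module. In
characteristic $p$, complexes are constructible $\mathbf Q_\ell$-complexes; they,
their morphisms and their subquotients are defined over some finite subfield of
$k$. A complex on a closed subset is identified with its extension by zero.

\section{Pencils, weak Lefschetz, and perverse subquotients}

We use four known facts.

\begin{description}
\item[(P1)] A sheaf with support of dimension $\leq m$ lies in $\pD^{\leq m}$.
Direct image by a finite map is $t$-exact. If $f$ is affine with fibres of
dimension $\leq d$, then $Rf_!$ takes perverse sheaves into $\pD^{[0,d]}$. In
particular, $\HH^j_c(X;P)=0$ for $j<0$ if $X$ is affine and $P$ is perverse. See
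\cite[\S\S4.1--4.2]{BBD}.

\item[(P2)] If $P$ is perverse and a hyperplane $H$ contains the support of no
simple constituent of $P$, then $P|_H[-1]$ is perverse \cite[\S4.1]{BBD}. Hence,
for a complex $K$, a subquotient $P$ of $\pH^b(K)$ and a general $H$, the
perverse sheaf $P|_H[-1]$ is a subquotient of
$\pH^b(K)|_H[-1]=\pH^{b-1}(K|_H)$.

\item[(P3)] If $P$ is perverse on $\A^N$ and $H$ is a general hyperplane, there is
a surjection
\[
\HH^{j-1}_c(H;P|_H[-1])(-1)\longrightarrow\HH^j_c(\A^N;P)\qquad\text{for every } j\geq1.
\]
This is the Gysin lemma of \cite[\S3]{WZ}, deduced there from Deligne's weak
Lefschetz theorem.

\item[(P4)] If all stalks of a complex $G$ on a curve $C$ have colevel
$\geq\kappa$, then so does $\HH^*_c(C;G)$. In characteristic $p$ this is Deligne's
integrality theorem \cite[Th\'eor\`eme 5.2.2]{De}. Over $\mathbf C$, one reduces by
excision and the weight filtration to a polarizable variation of Hodge structure
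on a smooth curve. The assertion then follows from the description of the Hodge
filtration on its cohomology, and on its limits at the punctures, by the
logarithmic de Rham complex \cite{Zu}.
\end{description}

\begin{definition}
A complex $K$ on $\PP^N$ is \emph{$\kappa$-divisible} if
$\HH^*_c(\PP^N\setminus H;K)$ has colevel $\geq\kappa$ for \emph{every} hyperplane $H$.
For $N=0$, the only hyperplane is the empty set.
\end{definition}

This property is stable under shifts and extensions. If $V\subset\PP^N$ is defined
by forms of degrees at most $d_1,\ldots,d_r$, then Theorem~\ref{thm:EK} applies in
every affine chart. Thus $\Lambda_V$ is $\mu_0(N;d_1,\ldots,d_r)$-divisible.

\begin{lemma}\label{lem:pencil}
Let $K$ be a complex on $\PP^N$, with $N\geq1$.
\begin{enumerate}
\item If $K$ is $\kappa$-divisible, then $K|_{H'}$ is $(\kappa-1)$-divisible for every
hyperplane $H'$.
\item Suppose that for all $H'$ in a dense open set $\Omega$ of hyperplanes,
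$\HH^*_c(\PP^N\setminus H';K)$ has colevel $\geq\kappa$ and $K|_{H'}$ is
$(\kappa-1)$-divisible. Then $K$ is $\kappa$-divisible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be a linear subspace of codimension two, and let $\PP^1$ be the pencil of
hyperplanes containing $L$. The variety
\[
\{(x,H)\in\PP^N\times\PP^1: x\notin H\}
\]
is an $\A^1$-bundle over $\PP^N\setminus L$. Pull $K$ back to it, and let $G$ be the
direct image with compact support on $\PP^1$. Then
\begin{equation}\label{eq:pencil}
G_H=R\Gamma_c(\PP^N\setminus H;K),\qquad
R\Gamma(\PP^1;G)\simeq R\Gamma_c(\PP^N\setminus L;K)(-1)[-2].
\end{equation}

(1) Let $L$ be any hyperplane of $H'$. By \eqref{eq:pencil} and (P4),
$\HH^*_c(\PP^N\setminus L;K)$ has colevel $\geq\kappa-1$. Removing the open set
$\PP^N\setminus H'$ gives the same bound for $\HH^*_c(H'\setminus L;K)$.

(2) Given $H\notin\Omega$, choose $H'\in\Omega$ and put $L=H\cap H'$. By excision,
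$\HH^*_c(\PP^N\setminus L;K)$ has colevel $\geq\kappa-1$. So $\HH^*(\PP^1;G)$ has
colevel $\geq\kappa$. By (P4), so does $\HH^*_c(\PP^1\cap\Omega;G)$. The same bound
therefore holds for the stalks of $G$ at the finitely many remaining points, and
$H$ is one of these.
\end{proof}

\begin{lemma}\label{lem:hereditary}
If $K$ is $\kappa$-divisible, then so is every subquotient of every $\pH^b(K)$.
\end{lemma}

\begin{proof}
We use induction on $N$; the case $N=0$ is clear. Fix a hyperplane $H$, and put
$A=\PP^N\setminus H$.

Let $Q$ be a subquotient of some $\pH^b(K)$, and let $H'$ be a general hyperplane.
By Lemma~\ref{lem:pencil}(1), (P2) and the inductive hypothesis, $Q|_{H'}[-1]$ is
$(\kappa-1)$-divisible. Since $A\cap H'$ is the complement of a hyperplane in $H'$,
(P3) shows that
\begin{equation}\label{eq:positive}
\HH^j_c(A;Q)\text{ has colevel}\geq\kappa\text{ for all }j\geq1.
\end{equation}
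The groups with $j<0$ vanish by (P1). It remains to treat $j=0$.

Consider the spectral sequence
\begin{equation}\label{eq:ss}
E_2^{a,b}=\HH^a_c(A;\pH^b(K))\Rightarrow\HH_c^{a+b}(A;K).
\end{equation}
It is concentrated in $a\geq0$. So $E_\infty^{0,b}$ is a subobject of $E_2^{0,b}$, and
the quotient is a successive extension of subquotients of terms $E_2^{a,*}$ with
$a\geq2$. The subobject has colevel $\geq\kappa$ by hypothesis, and the quotient
has colevel $\geq\kappa$ by \eqref{eq:positive}. Hence $E_2^{0,b}$ has colevel
$\geq\kappa$.

Now write $Q=Q_1/Q_2$ with $Q_2\subset Q_1\subset\pH^b(K)$. By (P1), $\HH^0_c(A;Q_1)$
injects into $E_2^{0,b}$. We conclude by the exact sequence
\[
\HH^0_c(A;Q_1)\to\HH^0_c(A;Q)\to\HH^1_c(A;Q_2)
\]
and \eqref{eq:positive} for $Q_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hereditary} and Corollary~\ref{cor:components}]
Let $V\subset\PP^N$ be defined by the homogenized equations of $X$. Every subquotient
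$P$ of $\pH^b(\Lambda_X)$ is the restriction of a subquotient of $\pH^b(\Lambda_V)$.
So Lemma~\ref{lem:hereditary} gives the theorem for $j=0$.

For $0<j\leq N$, let $B$ be a general affine subspace of codimension $j$. Iterating
(P3) gives a surjection
\begin{equation}\label{eq:gysin}
\HH^0_c(B;P|_B[-j])(-j)\longrightarrow\HH^j_c(X;P).
\end{equation}
By (P2), $P|_B[-j]$ is a subquotient of $\pH^{b-j}(\Lambda_{X\cap B})$. The left side
therefore has colevel at least
$j+\mu_0(N-j;d_1,\ldots,d_r)=\mu_j(N;d_1,\ldots,d_r)$. For $j>N$ the group vanishes.

For the corollary, put $m=\dim Z$. Choose a smooth dense open $U\subset Z$ that meets
no other component of $X$. Then $\pH^m(\Lambda_X)$ restricts to $\Lambda_U[m]$ on $U$.
Its subquotients therefore include the intermediate extension of $\Lambda_U[m]$,
which is the intersection complex of $Z$.
\end{proof}

\section{Outer and inner projections}

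We first project from a centre that does not meet the variety.

\begin{lemma}\label{lem:outer}
Let $X\subset\A^N$ be closed of dimension $n$ and degree $\delta$, and let $i,a\geq0$.
For every subquotient $P$ of $\pH^{n-i}(\Lambda_X)$, the group $\HH^a_c(X;P)$ has
colevel at least
\[
a+\max\left\{0,\fl{\frac{n+i-a}{\delta}}-2i\right\}.
\]
\end{lemma}

\begin{proof}
Put $M=n+i+1$. A general linear map $\pi\colon\A^N\to\A^M$ is finite on $X$, and
$X'=\pi(X)$ has degree $\leq\delta$. For $x\neq x'$, the condition $\pi(x)=\pi(x')$ has
codimension $M$ in the space of linear maps. So the pairs of distinct points of $X$
identified by $\pi$ form a set of dimension at most $2n-M=n-i-1$. This bounds the
dimension of the support of the cokernel of
$\Lambda_{X'}\hookrightarrow\pi_*\Lambda_X$. By (P1), we get a surjection
\[
\pH^{n-i}(\Lambda_{X'})\longrightarrow\pi_*\pH^{n-i}(\Lambda_X).
\]

The polynomials of degree $\leq\delta$ that vanish on $X'$ have no other common zero.
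Indeed, given $x\notin X'$, project each component generically onto a hypersurface
that misses the image of $x$, and multiply the resulting equations. Let $V$ be the
zero locus of $2i+1$ general such polynomials. Then
\[
\dim(V\setminus X')\leq M-(2i+1)=n-i.
\]
The kernel of $\Lambda_V\to\Lambda_{X'}$ thus lies in $\pD^{\leq n-i}$, and
$\pH^{n-i}(\Lambda_V)\to\pH^{n-i}(\Lambda_{X'})$ is surjective.

It follows that $\pi_*P$ is a subquotient of $\pH^{n-i}(\Lambda_V)$.
Theorem~\ref{thm:hereditary} gives the bound $\mu_a(M;\delta,\ldots,\delta)$, with
$\delta$ repeated $2i+1$ times. This is the stated number.
\end{proof}

To pass from $\delta$ to $\delta-c+1$, we project from points of the variety.

\begin{situation}\label{sit}
Let $Y\subset\PP^N$ be irreducible and contained in no hyperplane, of dimension
$n\geq1$, codimension $c\geq1$ and degree $\delta$. Assume that the characteristic is
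zero or greater than $\delta$. Put $\varepsilon=\delta-c+1$.
\end{situation}

The first part of the next lemma is the classical trisecant lemma. We recall the
argument of \cite[IV.3.8]{Ha} to show how the characteristic enters.

\begin{lemma}\label{lem:trisecant}
In Situation~\ref{sit}, assume $c\geq2$, and let $o$ be a general point of $Y$.
\begin{enumerate}
\item Projection from $o$ maps $Y$ birationally onto a variety
$Y_1\subset\PP^{N-1}$ of degree $\delta-1$.
\item The directions of the lines through $o$ contained in $Y$ lie on a
hypersurface of degree $\leq\varepsilon$ in $\PP(T_oY)\simeq\PP^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a general secant line meets $Y$ in a third point. Then the same
holds for a general curve section $C$, which is integral and spans $\PP^{c+1}$. A
nonconstant linear projection of $C$ has degree $\leq\delta$ onto its image, so it is
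separable.

Take an irreducible family of collinear triples $(x,x',x'')$ of distinct points of
$C$ in which $(x,x')$ is general. Any two of the points determine the third up to
finitely many choices, so $(x,x'')$ and $(x',x'')$ are general too. Projection from
$x''$ is then \'etale at $x$ and at $x'$, over the same smooth point of the image.
Hence the tangent lines at $x$ and $x'$ are coplanar.

Lines that meet pairwise lie in one plane or pass through one point. The first case
is excluded because $c+1\geq3$. In the second case, projection from the common point
has zero differential, so it is constant and $C$ is a line. This is also impossible.

Thus projection from a general $o\in Y$ is generically injective. Its degree times
$\deg Y_1$ equals $\delta-1$. So it is separable, hence birational.

(2) Applying (1) $c-1$ times gives a birational linear projection of $Y$ onto a
hypersurface $Y'\subset\PP^{n+1}$ of degree $\varepsilon\geq2$. Let $g$ be the pullback
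of the equation of $Y'$. For general $o$, the projection maps the embedded tangent
space of $Y$ at $o$ onto a hyperplane, and this hyperplane is not contained in $Y'$.
So $g$ is not identically zero on that tangent space. Expand the restriction of $g$
in affine coordinates centred at $o$. Any nonzero homogeneous component vanishes on
the directions in question.
\end{proof}

\begin{lemma}\label{lem:inner}
In Situation~\ref{sit}, $P=\pH^n(\Lambda_Y)$ is $\fl{n/\varepsilon}$-divisible.
\end{lemma}

\begin{proof}
Put $\kappa=\fl{n/\varepsilon}$. If $c=1$ or $\kappa=0$, then $\Lambda_Y$ is
$\kappa$-divisible by Theorem~\ref{thm:EK}, and Lemma~\ref{lem:hereditary} applies.
We may thus assume $c\geq2$ and $n\geq\varepsilon\geq2$. We use induction on $N$.

Let $o$ be a general point of $Y$, and let
$\pi\colon\PP^N\setminus\{o\}\to\PP^{N-1}$ be the projection. Let $P^\circ$ and
$\Lambda^\circ$ be the restrictions of $P$ and $\Lambda_Y$ to $\PP^N\setminus\{o\}$.

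\medskip
\textbf{\textit{Step 1.}} \emph{The perverse sheaves $\pH^b(R\pi_!\Lambda^\circ)$ are
$\kappa$-divisible for $b\geq n$.}

Let $\widetilde Y$ be the blow-up of $Y$ at $o$, and let
$\rho\colon\widetilde Y\to Y_1$ be the induced morphism. It maps the exceptional
divisor isomorphically onto the linear space $E=\PP(T_oY)$. Let $F\subset E$ be the
set of lines through $o$ contained in $Y$. The map $\rho$ is a $\PP^1$-bundle over $F$
and has finite fibres elsewhere. We therefore have distinguished triangles
\begin{gather*}
R\pi_!\Lambda^\circ\to R\rho_*\Lambda\to\Lambda_E\xrightarrow{+1},\\
\rho_*\Lambda\to R\rho_*\Lambda\to\Lambda_F(-1)[-2]\xrightarrow{+1}.
\end{gather*}
By Lemma~\ref{lem:trisecant}(2), $F$ lies in a hypersurface $F_0\subset E$ of degree
$\leq\varepsilon$. In particular $\dim F\leq n-2$. Hence
$\pH^b(R\pi_!\Lambda^\circ)$ vanishes for $b>n$. For $b=n$, it is a successive
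extension of subquotients of
\[
\Lambda_E[n-1],\qquad\pH^n(\rho_*\Lambda),\qquad\pH^{n-2}(\Lambda_F)(-1).
\]
By Lemma~\ref{lem:hereditary}, it suffices to check that these three are
$\kappa$-divisible.
\begin{itemize}
\item The first is $(n-1)$-divisible, and $n-1\geq\fl{n/2}\geq\kappa$.
\item Since $\rho$ is birational, the cokernel of
$\Lambda_{Y_1}\hookrightarrow\rho_*\Lambda$ has support of dimension $<n$. So the second
is a quotient of $\pH^n(\Lambda_{Y_1})$. The variety $Y_1\subset\PP^{N-1}$ is as in
Situation~\ref{sit}, with the same $n$ and $\varepsilon$, and the inductive
hypothesis applies.
\item The third is a quotient of $\pH^{n-2}(\Lambda_{F_0})(-1)$. It is therefore
$(\fl{(n-2)/\varepsilon}+1)$-divisible, and this number is $\geq\kappa$ because
$\varepsilon\geq2$.
\end{itemize}

\medskip
\textbf{\textit{Step 2.}} \emph{If a hyperplane $H$ contains $o$, then
$\HH^*_c(\PP^N\setminus H;P)$ has colevel $\geq\kappa$.}

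The map $\pi$ is affine with fibres of dimension one. By (P1), $R\pi_!P^\circ$ lies in
$\pD^{\geq0}$. The fibre of $\Lambda^\circ[n]\to P^\circ$ lies in $\pD^{\leq-1}$, so
$R\pi_!$ takes it into $\pD^{\leq0}$. Consequently
\[
\pH^{n+a}(R\pi_!\Lambda^\circ)\longrightarrow\pH^a(R\pi_!P^\circ)
\]
is surjective for $a\geq0$. Step 1 and Lemma~\ref{lem:hereditary} show that
$R\pi_!P^\circ$ is $\kappa$-divisible. This proves the claim, since $\PP^N\setminus H$
is the inverse image of the complement of a hyperplane in $\PP^{N-1}$.

\medskip
\textbf{\textit{Step 3.}} A general hyperplane $H$ contains a general point of $Y$, so
Step 2 applies to it. By Bertini's theorem, $Y\cap H\subset H$ is as in
Situation~\ref{sit}, with dimension $n-1$ and the same $\varepsilon$. By (P2) and the
inductive hypothesis, $P|_H[-1]=\pH^{n-1}(\Lambda_{Y\cap H})$ is $(\kappa-1)$-divisible.
Lemma~\ref{lem:pencil}(2) now finishes the proof.
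\end{proof}

\section{Proofs of main theorems}

The two kinds of projection combine into one statement.

\begin{lemma}\label{lem:top}
Let $X\subset\A^N$ be closed of dimension $n$, and let $\varepsilon$ be admissible for
$X$. If $P$ is a subquotient of $\pH^n(\Lambda_X)$, then $\HH^j_c(X;P)$ has colevel
$\geq j+\fl{(n-j)/\varepsilon}$ for $0\leq j\leq n$.
\end{lemma}

\begin{proof}
If $\varepsilon=\delta$ or $j=n$, this is Lemma~\ref{lem:outer} with $i=0$. Otherwise,
let $B$ be a general affine subspace of codimension $j<n$. The projective closure
of $X\cap B$ is as in Situation~\ref{sit}, with dimension $n-j$ and the same
$\varepsilon$. By Lemmas~\ref{lem:inner} and~\ref{lem:hereditary},
$\HH^0_c(B;P|_B[-j])$ has colevel $\geq\fl{(n-j)/\varepsilon}$. Now use
\eqref{eq:gysin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
The intersection complex of $X$ is a subquotient of $\pH^n(\Lambda_X)$. If $X$ is
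cohomologically lci, then $\pH^n(\Lambda_X)=\Lambda_X[n]$. Apply Lemma~\ref{lem:top}
in both cases.
\end{proof}

For the projective case we need Barth's theorem for local complete intersections.
It is known; see \cite[\S9]{FL} and \cite{Ly}. We include the proof by Deligne's
method, which uses only perversity.

\begin{lemma}\label{lem:barth}
If $Y\subset\PP^N$ is cohomologically lci, of dimension $n$ and codimension $c\geq1$,
then $\HH^i(Y)_{\mathrm{prim}}=0$ for $i\leq n-c$.
\end{lemma}

\begin{proof}
Let $I$ be the kernel of $\Lambda_{\PP^N}\to\Lambda_Y$. It lies in $\pD^{\geq n+1}$, so
$K=I\boxtimes\Lambda_Y$ lies in $\pD^{\geq2n+1}$. Put
\[
W=\{[x:y]\in\PP^{2N+1}:x\neq0,\ y\neq0\}.
\]
Let $u\colon W\to\PP^{2N+1}$ be the inclusion, and let $v\colon W\to\PP^N\times\PP^N$ be
the natural $\mathbf G_m$-bundle. The complex $K'=Ru_*v^*K$ lies in $\pD^{\geq2n+2}$. It
vanishes on the linear space $L=\{x=y\}\subset W$, whose complement in $\PP^{2N+1}$ is
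a union of $N+1$ affine open sets. By (P1) and Mayer--Vietoris,
\[
\HH^i(W;v^*K)=\HH^i_c(\PP^{2N+1}\setminus L;K')=0\qquad\text{for } i<2n+2-N=n+2-c.
\]
By the Gysin sequence of $v$, the lowest nonzero group in
$\HH^*(K)=\HH^*(I)\otimes\HH^*(Y)$ injects into $\HH^*(W;v^*K)$. Hence $\HH^i(I)=0$ for
$i\leq n+1-c$. Finally, $\HH^i(Y)_{\mathrm{prim}}$ injects into $\HH^{i+1}(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projective}]
Item (2) follows from (1) and Lemma~\ref{lem:barth}. We prove (1) by induction on
$i$, for all $Y$ at once. The case $i=0$ is clear.

If $1\leq i<n$, then by (P1) the group $\HH^i(Y)$ injects into the cohomology of a
general linear section of dimension $i$. That section is cohomologically lci, and
$\varepsilon$ is admissible for it. So we may assume $i=n+j\geq1$ with $0\leq j\leq n$.

Let $\widehat Y\subset\A^{N+1}$ be the cone over $Y$. The Gysin sequence of the
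punctured cone gives an exact sequence
\[
\HH^{i-2}(Y)(-1)\to\HH^i(Y)\to\HH_c^{i+1}(\widehat Y).
\]
By induction, the left term has colevel at least
$1+\fl{(i-1)/\varepsilon}\geq\fl{(i+1)/\varepsilon}$. The perverse sheaves
$\pH^b(\Lambda_{\widehat Y})$ with $b\leq n$ are supported at the vertex. Hence the right
term equals $\HH^j_c(\widehat Y;\pH^{n+1}(\Lambda_{\widehat Y}))$. Since $\varepsilon$ is
admissible for $\widehat Y$, Lemma~\ref{lem:top} bounds its colevel below by
\[
j+\fl{\frac{n+1-j}{\varepsilon}}\geq\fl{\frac{n+1+j}{\varepsilon}}
=\fl{\frac{i+1}{\varepsilon}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may assume $\delta\geq2$. By the trace formula, it suffices to bound the colevels
of $\HH^*_c(X)$ and $\HH^*(Y)_{\mathrm{prim}}$. Item (1) follows from
Theorem~\ref{thm:affine} with $\varepsilon=\delta$.

For the other items, observe that if $m\geq\delta$ and $0\leq t<\delta$, then
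$(m-t)/(\delta-t)\geq m/\delta$. Take $t=c-1$ and $\varepsilon=\delta-t$. With $m=N-1$,
Theorem~\ref{thm:affine} gives (2). After replacing $\PP^N$ by the span of $Y$, we
take $m=n+1$, and Theorem~\ref{thm:projective}(2) gives (3). In both cases there is
nothing to prove if $m<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
By \eqref{eq:ss}, $\HH^*_c(X)$ is a successive extension of subquotients of the groups
$\HH^a_c(X;\pH^{n-i}(\Lambda_X))$ with $a,i\geq0$.

(1) The terms contributing to degree $n+j$ have $a=i+j$. Put $m=\fl{(n-j)/\delta}$. By
Lemma~\ref{lem:outer}, they have colevel at least $j+\max\{i,m-i\}\geq j+\ce{m/2}$.

(2) Only $i\leq e$ occurs, and $a+\fl{(n+i-a)/\delta}-2i\geq\fl{n/\delta}-2e$.

(3) Replace $\A^N$ by the span of $X$, so that $1\leq c\leq\delta-1$. Choose general
coordinates $(y,z)\in\A^n\times\A^c$. The homogeneous coordinate ring of the closure
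of $X$ is then finite of rank $\delta$ over that of the closure of $\A^n$. Let
$z^{(1)},\ldots,z^{(\delta)}$ be the conjugates of $z|_X$ over $k(y)$, repeated according
to the inseparable degree. For indeterminates $\xi=(\xi_1,\ldots,\xi_c)$, form the
Chow polynomial
\[
\Phi(y,z;\xi)=\prod_{a=1}^{\delta}\xi\cdot\bigl(z-z^{(a)}\bigr).
\]
It is the norm of an element of degree one, so it is a polynomial of degree
$\leq\delta$ in $(y,z)$. At any $y\in\A^n(k)$, the $z^{(a)}$ specialize to the points of
the fibre of $X$ over $y$, and every such point occurs. Hence $\Phi(y,z;\xi)$ vanishes
identically in $\xi$ exactly when $(y,z)\in X$.

The products of $\delta$ linear forms in $\xi$ make up a closed cone of dimension
$s=\delta(c-1)+1$. Choose $s$ linear functionals whose only common zero on this cone
is the origin. Applied to $\Phi$, they give $s$ equations of degree $\leq\delta$ with
zero locus $X$. By Theorem~\ref{thm:EK}, the colevel is at least
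\[
\ce{N/\delta}-s\geq\fl{n/\delta}-\delta(c-1)\geq\fl{n/\delta}-\delta(\delta-2).\qedhere
\]
\end{proof}

\section{Three examples}

The examples concern sharpness, the comparison with bounds from equations, and the
role of the hypothesis on singularities.

\begin{example}
Let $\delta\geq2$, and let $X\subset\A^{m\delta}$ be defined by
$\sum_{a=1}^m x_{a1}\cdots x_{a\delta}=1$. It is smooth, of degree $\delta$ and dimension
$n=m\delta-1$. Summing additive characters gives
\[
\#X(\F_q)=q^{n}-q^{m-1}\bigl(q^{\delta-1}-(q-1)^{\delta-1}\bigr)^m.
\]
This is $q^{m-1}$ times an integer prime to $p$, and $m-1=\fl{n/\delta}$. So the
exponents in Theorem~\ref{thm:count}(1) and (2) are attained by smooth varieties.
\end{example}

\begin{example}
Suppose that $X\subset\A^N$ lies in no hyperplane and has codimension $c\geq n$. Every
system of equations for $X$ has at least $c$ members of degree $\geq2$, and $2c\geq N$.
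So the bounds of \cite{EK} and \cite{WZ} for $\HH^n_c(X)$ are zero, whichever equations
are chosen.

If $X$ is smooth and irreducible, and the characteristic is zero or greater than
$\delta$, then Theorem~\ref{thm:affine} gives a positive bound whenever $\delta<N$. For an
affine chart of a smooth rational normal scroll we have $\varepsilon=2$, and the bound
is $\fl{n/2}$, however large the codimension.
\end{example}

\begin{example}
Two $n$-planes in $\A^{2n}$ that meet in a point have degree two and $2q^n-1$ points.
So some hypothesis such as irreducibility is needed in Question~\ref{question}.

For the refinement in Theorem~\ref{thm:count}(2), irreducibility is not enough. Embed
$\PP^1\times\PP^1$ in $\PP^5$ by $(u,t)\mapsto u\otimes\nu(t)$, where $\nu$ parametrizes a
smooth conic. Project from the point
\[
u_1\otimes\nu(t_1)+u_2\otimes\nu(t_2),
\]
where $u_1\neq u_2$ and $t_1\neq t_2$ are in $\PP^1(\F_q)$. The row space of this
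$2\times3$ matrix meets the conic only at $\nu(t_1)$ and $\nu(t_2)$. Hence the projection
identifies $(u_1,t_1)$ with $(u_2,t_2)$ and is otherwise injective.

The cone over the image is an irreducible threefold of degree four that spans $\A^5$.
Its number of points is
\[
1+(q-1)\bigl((q+1)^2-1\bigr)\equiv1\pmod q,
\]
although $\delta<N$. Here $\fl{n/\delta}=0$, so the example is consistent with a positive
answer to Question~\ref{question}.
\end{example}

\end{document}
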